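\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title[Twisted deformations of maximal submanifolds]{Twisted deformations of maximal submanifolds of dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Cod}{\mathcal{C}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theo}[Def]{Theorem}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{lemma}[Def]{Lemma}
\newtheorem{cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\begin{abstract}
We prove that every closed hyperbolic 3-manifold has a finite cover carrying a non-zero trace-free Codazzi tensor with values in a flat plane bundle. Such a tensor is a first order deformation of the cover as a maximal submanifold of the pseudo-hyperbolic space $\HH^{3,2}$. No arithmeticity and no totally geodesic surface is assumed. More generally, every flat bundle with a parallel quadratic form of non-zero signature has non-zero first cohomology on a finite cover, after twisting by a unitary character. This determines exactly which irreducible representations of $\mathrm{SL}_2(\C)$ have this property, and it has consequences for anti-de Sitter and flat space-times of dimension four.
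\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For $n\geq 2$ and $q\geq 1$, let $\HH^{n,q}$ be the set of vectors of norm $-1$ in $\R^{n,q+1}$. When $q=1$, this is the anti-de Sitter (AdS) space of dimension $n+1$. Let $M=\Gamma\backslash\HH^n$ be a closed oriented hyperbolic manifold. The sum of the inclusion $\Gamma\subset \mathrm{SO}(n,1)$ and of a morphism $u:\Gamma\to\mathrm{O}(q)$ is a representation in $\mathrm{O}(n,q+1)$, which we call \textbf{Fuchsian}. It preserves a totally geodesic copy of $\HH^n$. In this way $M$ becomes a maximal space-like submanifold, whose normal bundle is the flat Euclidean bundle with holonomy $u$.

\begin{Def}
Let $P$ be a flat Euclidean vector bundle over $M$. We denote by $\Cod(M,P)$ the space of \textbf{trace-free Codazzi tensors} with values in $P$. These are the sections $A$ of $\Sym^2T^*M\otimes P$ with $\tr A=0$ and $d^\nabla A=0$.
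\end{Def}

These equations are the Gauss--Codazzi--Ricci equations of maximal submanifolds, linearized at $M$. A non-zero solution is a first order deformation which leaves the Fuchsian locus.

\medskip
\noindent\textbf{Maximal surfaces.} If $n=2$ and $P$ is the trivial line bundle, then $\Cod(M,P)$ is the space of real parts of holomorphic quadratic differentials, and the Riemann--Roch theorem gives its dimension. Each of its elements comes from an AdS manifold. Since every globally hyperbolic maximal AdS 3-manifold with a closed Cauchy surface of genus at least two contains a unique maximal surface \cite{BBZ}, K.~Krasnov and J.-M.~Schlenker \cite{KS} could parametrize the moduli space of G.~Mess \cite{Mess} by these differentials. J.~Toulisse \cite{Tou} extended this picture to manifolds with particles.

\medskip
\noindent\textbf{Higher dimensions.} Much of the theory survives for $n\geq3$. Every deformation of a Fuchsian representation is discrete and faithful \cite{Bar,BK}, and preserves a unique complete maximal submanifold \cite{SST}. What is not known is whether there is anything to deform. The problem of deciding which lattices admit AdS deformations is raised in \cite[Section 5]{BBD}, in the same list as the questions answered in \cite{Tou}.

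By a result of J.~Lafontaine \cite{Laf}, the space $\Cod(M,\R)$ is isomorphic to $H^1(M;\R^{n,1})$. The same group governs the deformations of $M$ as a flat space-time and as a conformally flat manifold. For $n=3$ no index formula produces classes in it, and it vanishes for infinitely many manifolds \cite{Kap94,Sca,FP}. It is an open problem whether it is always non-zero on some finite cover; see \cite{Kap94,Kap08} for the background. To our knowledge, all known classes come from special features of the manifold, such as totally geodesic surfaces \cite{JM}, branched versions of them \cite{BS}, symmetries, or arithmeticity \cite{Raj}. The positive answer for trivial coefficients \cite{Agol} does not apply to $\R^{3,1}$.

We solve this problem for all closed hyperbolic 3-manifolds, provided that one more time-like direction is allowed.

\begin{theo}\label{codazzi}
Every closed oriented hyperbolic 3-manifold has a finite cover $N$ with a flat oriented Euclidean plane bundle $P$ such that $\Cod(N,P)\neq0$. Equivalently, $H^1(N;\R^{3,1}\otimes\chi)\neq0$ for some character $\chi:\pi_1(N)\to\mathrm{U}(1)$.
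\end{theo}

The only property of $\R^{3,1}$ that we use is that $3\neq1$.

\begin{theo}\label{main}
Let $M$ be a closed oriented hyperbolic 3-manifold, and let $F$ be a real flat vector bundle over $M$ with a parallel non-degenerate symmetric form of signature $(r,s)$, where $r\neq s$. Then there exist a finite cover $N$ of $M$, a fibration of $N$ over the circle with connected fiber $S$, and a character $\chi:\pi_1(N)\to\mathrm{U}(1)$ trivial on $\pi_1(S)$, such that
$$H^1(N;F\otimes\chi)\neq0.$$
\end{theo}

The condition $r\neq s$ cannot be removed. The Killing form of $\so(3,1)$ has signature $(3,3)$, and the vanishing behind Calabi--Weil rigidity persists on every cover and for every unitary twist. The Killing form of $\so(3,2)$, on the other hand, has signature $(6,4)$. So this robust form of rigidity fails for every AdS 4-manifold whose Cauchy hypersurface admits a hyperbolic metric, whether it is Fuchsian or not.

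In Section \ref{consequences} we draw three conclusions. First, we find all the irreducible representations of $\mathrm{SL}_2(\C)$ for which Theorem \ref{codazzi} holds (Theorem \ref{dichotomy}). Second, the monodromy of some virtual fibration has an eigenvalue of modulus one on the AdS deformation space of the fiber (Corollary \ref{elliptic}). Third, the corresponding doubly degenerate surface group is the linear holonomy of a flat space-time which has a complete, uniformly convex Cauchy hypersurface and is not a cone (Corollary \ref{flat}).

\medskip
\noindent\textbf{What remains open.} These results fall short of a full answer to the question of \cite{BBD} in two respects. We do not prove that $\chi$ can be chosen of finite order, which would settle the untwisted problem. We also do not prove that the tensors of Theorem \ref{codazzi} are tangent to paths of representations in $\mathrm{O}(3,3)$; the Ricci equation imposes a quadratic condition on such tangent vectors.

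\medskip
\noindent\textbf{Method.} We replace the Riemann--Roch theorem by the eta invariant of the signature operator with coefficients in $F$. This operator goes back to G.~Lusztig \cite{Lus}, and the facts about eta invariants that we need are due to M.~Atiyah, V.~Patodi and I.~Singer \cite{APS2,APS3}. Detecting cohomology by the jumps of such an invariant is a classical idea in knot theory; see J.~Levine \cite{Lev} and M.~Farber and J.~Levine \cite{FL}. The new point is that a jump can be forced without computing anything on $M$. A torsion character with non-zero self-linking changes the eta invariant by a non-integer. We arrange that such a character can be deformed to the trivial one on a cyclic cover. A theorem of Y.~Liu and H.~Sun \cite{LS} shows that this configuration occurs virtually in every closed hyperbolic 3-manifold.

\section{Codazzi tensors}\label{seccodazzi}

Let $M=\Gamma\backslash\HH^3$ be closed, and let $V$ be the flat bundle with fiber $\R^{3,1}$. For a Fuchsian representation with normal bundle $P$, the adjoint bundle splits as
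$$\so(3,q+1)=\so(3,1)\oplus\so(P)\oplus(V\otimes P).$$
The first summand has no first cohomology, by Calabi--Weil rigidity. The second one deforms the flat bundle $P$. The third one is described by the following statement, which is due to Lafontaine \cite{Laf} when $P$ is trivial.

\begin{prop}\label{lafontaine}
For every flat Euclidean bundle $P$, there is an isomorphism $\Cod(M,P)\cong H^1(M;V\otimes P)$.
\end{prop}

\begin{proof}
The position vector gives a splitting $V=TM\oplus\R$, in which the flat connection of $V\otimes P$ is
$$\widehat\nabla(X,u)=(\nabla X+u\,\Id,\ du+X^\flat).$$
A 1-form with values in $V\otimes P$ is a pair $(A,\alpha)$, with $A:TM\to TM\otimes P$ and $\alpha:TM\to P$. Subtracting $\widehat\nabla(\alpha^\sharp,0)$, we can assume that $\alpha=0$. The form $(A,0)$ is closed if and only if $A$ is symmetric and $d^\nabla A=0$. It is exact if and only if $A=u\,\Id-\nabla^2u$ for a section $u$ of $P$. The trace of this last tensor is $(\nabla^*\nabla+3)u$, and the operator $\nabla^*\nabla+3$ is invertible. So each class contains exactly one form $(A,0)$ with $A$ trace-free.
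\end{proof}

A flat oriented Euclidean plane bundle is the same thing as a flat Hermitian line bundle. Hence Theorem \ref{codazzi} is the case $F=V$ of Theorem \ref{main}.

\section{The twisted signature operator}

In this section $N$ is a closed oriented Riemannian 3-manifold, and $F$ is a real flat bundle over $N$ with a parallel form $b$ of signature $(r,s)$. We set $\sigma:=r-s$. A \textbf{character} is a morphism $\chi:\pi_1(N)\to\mathrm{U}(1)$, and $L_\chi$ denotes the associated flat Hermitian line bundle.

\subsection{Eta invariants}

Let $A$ be a first order self-adjoint elliptic differential operator on $N$. We denote by $\eta(A)$ its eta invariant, and we set
$$\xi(A):=\tfrac12\big(\eta(A)+\dim\ker A\big).$$
We use the following result; see \cite[Sections 2 and 4]{APS3} or \cite[Section 1.13]{Gil}.

\begin{theo}[Atiyah, Patodi, Singer]\label{aps}
Let $(A_t)$ be a smooth family of such operators on a fixed Hermitian bundle.
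\begin{itemize}
\item[i.] The function $t\mapsto\xi(A_t)\in\R/\Z$ is smooth. Its derivative is the integral over $N$ of a density which depends only on the germ of the pair $(A_t,\dot A_t)$ at each point, up to unitary conjugation.
\item[ii.] If every $A_t$ is invertible, then $t\mapsto\eta(A_t)\in\R$ is continuous.
\end{itemize}
\end{theo}

For a character $\chi$, let $A_\chi$ be the operator $A$ twisted by $L_\chi$, and set
\begin{equation}\label{defR}
R_\chi(A):=\xi(A_\chi)-\xi(A)\in\R/\Z.
\end{equation}
The operators $A_\chi$ and $A$ are locally isomorphic. So by (i), $R_\chi(A)$ is unchanged when $A$ moves in a smooth family. It is additive under direct sums. Since $\xi(-A)=\dim\ker A-\xi(A)$, we also have $R_\chi(-A)=-R_\chi(A)$.

The basic example is the odd signature operator
$$B(f,\alpha):=(d^*\alpha,\ df+*d\alpha),\qquad (f,\alpha)\in\Omega^0(N)\oplus\Omega^1(N).$$
We write $\rho(N,\chi):=\eta(B_\chi)-\eta(B)$.

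\begin{lemma}\label{rho}
Let $p$ be an odd prime and $x\in H^1(N;\Z/p)$. Let $\psi:=e^{2\pi i x/p}$ be the associated character, and let $\beta$ be the Bockstein morphism. If $\langle x\cup\beta x,[N]\rangle\neq0$, then $\rho(N,\psi)$ has order exactly $p$ in $\R/\Z$.
\end{lemma}

\begin{proof}
If the pair $(N,x)$ bounds a 4-manifold, then $\rho(N,\psi)$ is a difference of two signatures \cite[Theorem 2.2]{APS2}, hence an integer. So $\rho$ defines a morphism from the oriented bordism group $\Omega_3(B\Z/p)\cong H_3(B\Z/p;\Z)\cong\Z/p$ to $\R/\Z$. On the lens space $L(p,1)$ with its standard character, it takes the value $\pm2/p$ \cite[Proposition 2.12]{APS2}. So this morphism is injective. The hypothesis says that the class of $(N,x)$ is non-zero.
\end{proof}

\subsection{Indefinite coefficients}

Choose an orthogonal splitting $F=F^+\oplus F^-$ into a positive and a negative subbundle. It need not be parallel. Let $\iota$ be the involution equal to $\pm1$ on $F^\pm$, and let $\star:=*\otimes\iota$. On forms with values in $F\otimes L_\chi$, we consider the flat differential $d$ and the scalar product
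$$\langle\alpha,\alpha'\rangle:=\int_Nb(\alpha\wedge\star\overline{\alpha'}).$$
As $b$ is parallel, Stokes' formula gives $d^*=-\star d\,\star$ on 1-forms and $d^*=\star\, d\,\star$ on 2-forms. It also shows that $\star d$ is symmetric on 1-forms. Hence
$$D_\chi(f,\alpha):=(d^*\alpha,\ df+\star d\alpha)$$
is a self-adjoint operator on $\Omega^0\oplus\Omega^1$, whose square is the Hodge Laplacian $dd^*+d^*d$. In particular $D_\chi$ is elliptic, and
\begin{equation}\label{kernel}
\ker D_\chi\cong H^0(N;F\otimes\chi)\oplus H^1(N;F\otimes\chi).
\end{equation}

\begin{Def}
We set $\eta_N(\chi):=\eta(D_\chi)$. We say that $\chi$ is \textbf{regular} if $D_\chi$ is invertible.
\end{Def}

On a finite cover of $N$, we always use the metric and the splitting pulled back from $N$. The function $\eta_N$ has three properties.

\begin{prop}\label{constant}
The set of regular characters is open, and $\eta_N$ is locally constant on it.
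\end{prop}

\begin{proof}
For a closed real 1-form $\omega$, denote by $e^{i\omega}$ the character $\gamma\mapsto\exp(i\int_\gamma\omega)$. The characters close to $\chi$ have the form $\chi e^{i\omega}$ with $\omega$ small. The corresponding operators act on one fixed bundle and differ from $D_\chi$ by small terms of order zero. This proves openness.

Consider the family $A_t:=D_{\chi e^{it\omega}}$. On a ball, $\omega$ is exact and $L_\chi$ is trivial. So the germ of $(A_t,\dot A_t)$ is independent of $t$ and of $\chi$, up to unitary conjugation. By Theorem \ref{aps}, there is a constant $c(\omega)$, independent of $\chi$, such that
$$\xi(D_{\chi e^{it\omega}})=\xi(D_\chi)+c(\omega)\,t\mod\Z.$$
Take $\chi=1$. Since $F$ is real, complex conjugation shows that $D_{e^{it\omega}}$ and $D_{e^{-it\omega}}$ have the same spectrum. So $2c(\omega)t\in\Z$ for all $t$, and $c(\omega)=0$. Along a segment of regular characters, the function $\eta_N=2\xi$ is therefore both continuous and constant modulo $2$. Hence it is constant.
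\end{proof}

\begin{prop}\label{covers}
Let $\tau$ be a character of order $p$, and let $N'\to N$ be the cyclic cover associated to its kernel. For every character $\chi$ of $N$, we have
$$\eta_{N'}(\chi)=\sum_{j=0}^{p-1}\eta_N(\chi\tau^j).$$
\end{prop}

\begin{proof}
Decompose the forms on $N'$ into eigenspaces of the deck group. The operator $D_\chi$ of $N'$ becomes the direct sum of the operators $D_{\chi\tau^j}$ of $N$.
\end{proof}

\begin{prop}\label{congruence}
For every character $\chi$, we have
$$\eta_N(\chi)-\eta_N(1)\equiv\sigma\,\rho(N,\chi)\mod\Z.$$
\end{prop}

\begin{proof}
Let $D:=D_1$. Its principal symbol preserves the splitting of $F$. On $F^+$ it is the symbol of $B$. On $F^-$ it is the symbol of $(f,\alpha)\mapsto(d^*\alpha,df-*d\alpha)$, and this operator is conjugate to $-B$ by the map $(f,\alpha)\mapsto(-f,\alpha)$.

The first Chern class of a complexified real bundle is 2-torsion, and complex bundles over a 3-manifold are classified by their rank and first Chern class. So the bundles $(F^\pm\otimes\C)^{\oplus2}$ are trivial. After a unitary conjugation, $D\oplus D$ thus has the same principal symbol as $B^{\oplus2r}\oplus(-B)^{\oplus2s}$. The segment between these two operators consists of self-adjoint elliptic operators. The properties of the invariant (\ref{defR}) give
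$$2R_\chi(D)=2\sigma R_\chi(B).$$
Finally, $2R_\chi(A)\equiv\eta(A_\chi)-\eta(A)$ modulo $\Z$, for every $A$.
\end{proof}

\section{Existence of twisted cohomology}

In this section we prove Theorem \ref{main}. As $\sigma=r-s$ is non-zero, we can fix an odd prime $p$ which does not divide $\sigma$. There are four steps.
\begin{enumerate}
\item[\textbf{Step 1}] Construct a model manifold with a character of non-zero self-linking, which can be deformed to the trivial character on a cyclic cover.
\item[\textbf{Step 2}] Transfer this configuration to a fibered cover of $M$.
\item[\textbf{Step 3}] Show that the eta invariant is not constant on some component of a group of characters.
\item[\textbf{Step 4}] Find a non-regular character which factors through a fibration.
\end{enumerate}

The characters of a closed manifold $N$ form a compact abelian Lie group. Its identity component is the torus $T_N:=H^1(N;\R)/H^1(N;\Z)$. It is the whole group when $H_1(N;\Z)$ is torsion-free. Pulling back by a continuous map sends identity components to identity components.

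\subsection{First step}

\begin{prop}\label{model}
There exist a closed oriented 3-manifold $N_0$, a class $x\in H^1(N_0;\Z/p)$ and a character $\tau\in T_{N_0}$ of order $p$ with the following properties.
\begin{itemize}
\item[i.] $\langle x\cup\beta x,[N_0]\rangle\neq0$.
\item[ii.] The cyclic cover $N_0'$ associated to $\tau$ has torsion-free first homology.
\end{itemize}
\end{prop}

\begin{proof}
Let $\Sigma$ be the compact Riemann surface defined by $w^2=z^p-1$, which has genus $(p-1)/2$. Let $h$ be its automorphism $(z,w)\mapsto(e^{2\pi i/p}z,w)$. The quotient of $\Sigma$ by $h$ is a sphere, so $h$ fixes no non-zero vector in $H_1(\Sigma;\Z)\cong\Z^{p-1}$. As $h$ has order $p$, its characteristic polynomial on this group is $1+t+\dots+t^{p-1}$. The cokernel of $h-1$ therefore has order $p$.

Let $N_0$ be the mapping torus of $h$. We obtain $H_1(N_0;\Z)\cong\Z\oplus\Z/p$. Let $x$ be the projection onto the second factor. It is not the reduction of an integral class, so its integral Bockstein is Poincar\'e dual to a generator of the torsion subgroup of $H_1(N_0;\Z)$. The class $x$ does not vanish on this generator, which proves (i).

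The fibration gives a surjection $\pi_1(N_0)\to\Z$. Let $\tau$ be its composition with $k\mapsto e^{2\pi ik/p}$. Then $\tau$ belongs to $T_{N_0}$. The associated cover is the mapping torus of $h^p=\mathrm{id}$, that is, $\Sigma\times S^1$. This proves (ii).
\end{proof}

\begin{rem}
For $F=V$ one can take $p=3$. Then $N_0$ is a flat manifold, and $N_0'$ is the 3-torus.
\end{rem}

\subsection{Second step}

This is the only place where we use that $M$ is hyperbolic. We need two theorems.

\begin{theo}[Agol \cite{Agol}]
Every closed hyperbolic 3-manifold has a finite cover which fibers over the circle.
\end{theo}

\begin{theo}[Liu, Sun \cite{LS}]
Let $M$ be a closed oriented hyperbolic 3-manifold and $N_0$ a closed connected oriented 3-manifold. Then some finite cover of $M$ admits a map of degree one to $N_0$.
\end{theo}

Applying them in this order, we obtain a finite cover $N$ of $M$ which fibers over the circle, together with a map $f:N\to N_0$ of degree one. We still write $x$ and $\tau$ for their pull-backs to $N$, and we set $\psi:=e^{2\pi ix/p}$.

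A map of degree one is surjective on fundamental groups, so $\tau$ still has order $p$. Let $N'\to N$ be the associated cover. The map $f$ lifts to a map $N'\to N_0'$. Proposition \ref{model} now gives three facts.
\begin{itemize}
\item[(a)] $\langle x\cup\beta x,[N]\rangle\neq0$.
\item[(b)] $\tau$ belongs to $T_N$.
\item[(c)] The restriction of $\psi$ to $\pi_1(N')$ belongs to $T_{N'}$, since it is pulled back from $N_0'$.
\end{itemize}

\subsection{Third step}

\begin{prop}\label{jump}
On one of the manifolds $N$ and $N'$, there are two characters of finite order which lie in the same connected component of the group of characters and have different eta invariants.
\end{prop}

\begin{proof}
Assume the contrary. By (b), we have $\eta_N(\psi\tau^j)=\eta_N(\psi)$ and $\eta_N(\tau^j)=\eta_N(1)$ for all $j$. By (c), we have $\eta_{N'}(\psi)=\eta_{N'}(1)$. Proposition \ref{covers} then gives
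$$p\,\eta_N(\psi)=\eta_{N'}(\psi)=\eta_{N'}(1)=p\,\eta_N(1).$$
This is an equality of real numbers, so $\eta_N(\psi)=\eta_N(1)$. By Proposition \ref{congruence}, the number $\sigma\rho(N,\psi)$ is an integer.

However, $\rho(N,\psi)$ has order $p$ in $\R/\Z$ by (a) and Lemma \ref{rho}. Since $p$ does not divide $\sigma$, this is a contradiction.
\end{proof}

\subsection{Fourth step}

Let $N_1$ be the manifold given by Proposition \ref{jump}, and let $\chi_1,\chi_2$ be the two characters. As a cover of $N$, the manifold $N_1$ carries a nowhere vanishing closed 1-form. The classes of such forms make up a non-empty open cone $U$ in $H^1(N_1;\R)$. When the class is rational, the kernel of the form is tangent to the fibers of a fibration over the circle \cite{Tis}.

\begin{prop}\label{nonregular}
There exist a character $\chi_0$ of finite order, a rational class $v\in U$ and a real number $t$ such that $\chi_0e^{2\pi itv}$ is not regular.
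\end{prop}

\begin{proof}
If $\chi_1$ or $\chi_2$ is not regular, we take it as $\chi_0$, with $t=0$. Assume that both are regular. By Proposition \ref{constant}, there is a neighborhood $O$ of $\chi_2\chi_1^{-1}$ in $T_{N_1}$ such that $\eta_{N_1}(\chi_1\chi)=\eta_{N_1}(\chi_2)$ for all $\chi\in O$.

Choose $v_0\in U$ with rationally independent coordinates. The line spanned by $v_0$ has dense image in $T_{N_1}$, so $e^{2\pi it_0v_0}\in O$ for some $t_0$. Let $v\in U$ be a rational class close enough to $v_0$ that $e^{2\pi it_0v}\in O$. The function
$$t\longmapsto\eta_{N_1}(\chi_1e^{2\pi itv})$$
takes different values at $0$ and at $t_0$. By Proposition \ref{constant}, this path contains a non-regular character. We take $\chi_0=\chi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N_2\to N_1$ be the finite cover associated to the kernel of $\chi_0$. The class $v$ defines a fibration of $N_2$ over the circle, which we can take with connected fiber $S$. The pull-back $\chi$ of $\chi_0e^{2\pi itv}$ is trivial on $\pi_1(S)$. It is not regular, because elements of the kernel pull back to elements of the kernel. By (\ref{kernel}), one of the spaces $H^0(N_2;F\otimes\chi)$ and $H^1(N_2;F\otimes\chi)$ is non-zero.

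Let $\phi_j$ be the automorphism of $H^j(S;F\otimes\C)$ induced by the monodromy. The Wang sequence gives a number $\lambda$ of modulus one, determined by $\chi$, such that $H^0(N_2;F\otimes\chi)\cong\ker(\phi_0-\lambda)$ and such that the sequence
\begin{equation}\label{wang}
0\longrightarrow\operatorname{coker}(\phi_0-\lambda)\longrightarrow H^1(N_2;F\otimes\chi)\longrightarrow\ker(\phi_1-\lambda)\longrightarrow0
\end{equation}
is exact. The kernel and the cokernel of $\phi_0-\lambda$ have the same dimension. So $H^1(N_2;F\otimes\chi)\neq0$ in both cases, and $N_2$ is the required cover.
\end{proof}

\section{Consequences}\label{consequences}

Throughout this section, $M=\Gamma\backslash\HH^3$ is a closed oriented hyperbolic 3-manifold.

\subsection{Deformations of the manifold itself}

The finite cover in Theorem \ref{codazzi} can be traded for a higher codimension.

\begin{cor}
For some $q$, the group $\Gamma$ has a Fuchsian representation in $\mathrm{O}(3,q+1)$ whose normal bundle $P$ satisfies $\Cod(M,P)\neq0$.
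\end{cor}

\begin{proof}
Push forward to $M$ the plane bundle and the tensor given by Theorem \ref{codazzi}.
\end{proof}

\subsection{Other coefficients}

We lift $\Gamma$ to $\mathrm{SL}_2(\C)$. The irreducible complex representations of this real Lie group are
$$E_{k,l}:=\Sym^k(\C^2)\otimes\overline{\Sym^l(\C^2)},\qquad k,l\geq0.$$
For example, $E_{1,1}$ is the complexification of $\R^{3,1}$, and $E_{2,2}$ governs the deformations of $M$ as a convex projective manifold.

\begin{theo}\label{dichotomy}
The following statements are equivalent.
\begin{itemize}
\item[i.] There exist a finite cover $N$ of $M$ and a character $\chi:\pi_1(N)\to\mathrm{U}(1)$ with $H^1(N;E_{k,l}\otimes\chi)\neq0$.
\item[ii.] $k=l$.
\end{itemize}
\end{theo}

\begin{proof}
If $k\neq l$, then $E_{k,l}$ is not isomorphic to its twist by the Cartan involution. In this case the cohomology vanishes for every cocompact lattice and every unitary twist, by the theorem of A.~Borel and N.~Wallach \cite[Chapter VII, Theorem 6.7]{BW}.

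Assume that $k=l$. The representation $E_{k,k}$ is the complexification of the space $F$ of Hermitian matrices of size $k+1$, on which $g\in\Sym^k\mathrm{SL}_2(\C)$ acts by $H\mapsto gHg^*$. In the standard unitary basis, the invariant bilinear form of $\Sym^k(\C^2)$ has a real orthogonal matrix $\varepsilon$, with $\varepsilon^T=\pm\varepsilon$ and $g^T\varepsilon g=\varepsilon$.

Set $\iota(H):=\varepsilon^{-1}H^T\varepsilon$. This is an involution of $F$, orthogonal for the positive definite form $\tr(HH')$. It satisfies $\iota(gHg^*)=(g^*)^{-1}\iota(H)g^{-1}$. So
$$b(H,H'):=\tr\big(H\,\iota(H')\big)$$
is an invariant non-degenerate symmetric form, for which $r-s$ is the trace of $\iota$. The complexification of $\iota$ is, up to sign, the exchange of the two factors of $\Sym^k(\C^2)\otimes\Sym^k(\C^2)$. Hence $r-s=\pm(k+1)\neq0$, and Theorem \ref{main} applies.
\end{proof}

\subsection{The dynamics of the monodromy}

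M.~Kapovich \cite{Kap98} proved that the monodromy of a hyperbolic surface bundle with fiber $S$ has no eigenvalue of modulus one on $H^1(S;\so(3,1))$. For AdS manifolds, the situation is virtually the opposite.

\begin{cor}\label{elliptic}
Let $\varrho:\Gamma\to\mathrm{SO}(3,2)$ be a representation which is either Fuchsian or Zariski dense. Then $M$ has a fibered finite cover, with fiber $S$, whose monodromy has an eigenvalue of modulus one on $H^1(S;\so(3,2)_{\mathrm{Ad}\varrho})$. The same holds for Zariski dense representations in $\mathrm{SO}(4,1)$ or $\mathrm{SL}_4(\R)$.
\end{cor}

\begin{proof}
The Killing forms of the three Lie algebras have signatures $(6,4)$, $(4,6)$ and $(9,6)$. We apply Theorem \ref{main} to the adjoint bundle $F$, and obtain a cover $N$ with fiber $S$.

The space $H^0(S;F)$ is invariant under $\pi_1(N)$, which acts on it through $\Z$. If it were non-zero, it would contain an invariant subspace of dimension one or two. This is impossible. In the Zariski dense case $\pi_1(N)$ acts irreducibly on $F$, and in the Fuchsian case $F$ is the sum of two irreducible representations, of dimensions $6$ and $4$. So $H^0(S;F)=0$, and the sequence (\ref{wang}) gives $\ker(\phi_1-\lambda)\neq0$.
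\end{proof}

\subsection{Flat space-times}

In Minkowski space, a Codazzi tensor gives an actual space-time and not only a first order deformation. We say that a space-like hypersurface is \textbf{uniformly convex} if its principal curvatures lie in a compact subset of $(0,+\infty)$.

\begin{cor}\label{flat}
The manifold $M$ has a fibered finite cover, with fiber $S$, for which the following holds. There is a flat globally hyperbolic 4-manifold with a complete uniformly convex Cauchy hypersurface diffeomorphic to $S\times\R$, whose linear holonomy is the inclusion $\pi_1(S)\subset\mathrm{SO}(3,1)$, and whose holonomy has no fixed point in $\R^{3,1}$.
\end{cor}

\begin{proof}
Let $N$, $S$ and $\chi$ be given by Theorem \ref{main} for $F=V$. Proposition \ref{lafontaine} provides a non-zero tensor $A\in\Cod(N,L_\chi)$. The bundle $L_\chi$ is trivial on the infinite cyclic cover $\widehat N=\pi_1(S)\backslash\HH^3$. So $A$ lifts to a complex Codazzi tensor on $\widehat N$, which is bounded because $N$ is compact.

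As in the previous proof, $H^0(S;V)=0$. By (\ref{wang}), the class of $A$ in $H^1(S;V\otimes\C)$ is non-zero. Let $A_1$ be the real or the imaginary part of $A$, chosen so that its class is non-zero. For $t>0$ small enough, the eigenvalues of the Codazzi tensor $C:=\Id+tA_1$ lie in $[1/2,3/2]$.

On $\HH^3$, the $\R^{3,1}$-valued form $(C,0)$ is closed, so it has a primitive $\Phi:\HH^3\to\R^{3,1}$. This map is a space-like immersion whose unit normal at $\Phi(y)$ is $y$. Its induced metric is $g_{\HH^3}(C\cdot,C\cdot)$, which is complete, and its shape operator is $C^{-1}$. A complete space-like immersion is an embedding onto an entire graph.

The map $\Phi$ is equivariant under an affine action of $\pi_1(S)$. Since $(\Id,0)=\widehat\nabla(0,1)$ is exact, the translation part of this action has class $t[A_1]\neq0$. So the action has no fixed point. It is free and properly discontinuous on the graph, and therefore also on its domain of dependence. The quotient of this domain is the required space-time.
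\end{proof}

\begin{thebibliography}{BBD{\etalchar{+}}12}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[Ago13]{Agol} I.~Agol. The virtual Haken conjecture. With an appendix by I.~Agol, D.~Groves and J.~Manning. \emph{Doc. Math.} 18 (2013).

\bibitem[APS75]{APS2} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer. Spectral asymmetry and Riemannian geometry II. \emph{Math. Proc. Cambridge Philos. Soc.} 78 (1975).

\bibitem[APS76]{APS3} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer. Spectral asymmetry and Riemannian geometry III. \emph{Math. Proc. Cambridge Philos. Soc.} 79 (1976).

\bibitem[Bar15]{Bar} T.~Barbot. Deformations of Fuchsian AdS representations are quasi-Fuchsian. \emph{J. Differential Geom.} 101 (2015).

\bibitem[BBD+12]{BBD} T.~Barbot, F.~Bonsante, J.~Danciger, W.~M. Goldman, F.~Gu\'eritaud, F.~Kassel, K.~Krasnov, J.-M. Schlenker and A.~Zeghib. Some open questions on anti-de Sitter geometry. arXiv:1205.6103.

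\bibitem[BBZ07]{BBZ} T.~Barbot, F.~B\'eguin and A.~Zeghib. Constant mean curvature foliations of globally hyperbolic spacetimes locally modelled on $\mathrm{AdS}_3$. \emph{Geom. Dedicata} 126 (2007).

\bibitem[BK23]{BK} J.~Beyrer and F.~Kassel. $\HH^{p,q}$-convex cocompactness and higher higher Teichm\"uller spaces. arXiv:2305.15031.

\bibitem[BS06]{BS} A.~Bart and K.~P. Scannell. The generalized cuspidal cohomology problem. \emph{Canad. J. Math.} 58 (2006).

\bibitem[BW00]{BW} A.~Borel and N.~Wallach. \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}. Second edition, Amer. Math. Soc., 2000.

\bibitem[FL96]{FL} M.~Farber and J.~Levine. Jumps of the eta-invariant. \emph{Math. Z.} 223 (1996).

\bibitem[FP08]{FP} S.~Francaviglia and J.~Porti. Rigidity of representations in $\mathrm{SO}(4,1)$ for Dehn fillings on 2-bridge knots. \emph{Pacific J. Math.} 238 (2008).

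\bibitem[Gil95]{Gil} P.~B. Gilkey. \emph{Invariance theory, the heat equation, and the Atiyah--Singer index theorem}. Second edition, CRC Press, 1995.

\bibitem[JM87]{JM} D.~Johnson and J.~J. Millson. Deformation spaces associated to compact hyperbolic manifolds. In \emph{Discrete groups in geometry and analysis}, Birkh\"auser, 1987.

\bibitem[Kap94]{Kap94} M.~Kapovich. Deformations of representations of discrete subgroups of $\mathrm{SO}(3,1)$. \emph{Math. Ann.} 299 (1994).

\bibitem[Kap98]{Kap98} M.~Kapovich. On the dynamics of pseudo-Anosov homeomorphisms on representation varieties of surface groups. \emph{Ann. Acad. Sci. Fenn. Math.} 23 (1998).

\bibitem[Kap08]{Kap08} M.~Kapovich. Kleinian groups in higher dimensions. In \emph{Geometry and dynamics of groups and spaces}, Birkh\"auser, 2008.

\bibitem[KS07]{KS} K.~Krasnov and J.-M. Schlenker. Minimal surfaces and particles in 3-manifolds. \emph{Geom. Dedicata} 126 (2007).

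\bibitem[Laf83]{Laf} J.~Lafontaine. Modules de structures conformes plates et cohomologie de groupes discrets. \emph{C. R. Acad. Sci. Paris} 297 (1983).

\bibitem[Lev94]{Lev} J.~Levine. Link invariants via the eta invariant. \emph{Comment. Math. Helv.} 69 (1994).

\bibitem[LS18]{LS} Y.~Liu and H.~Sun. Virtual 1-domination of 3-manifolds. \emph{Compos. Math.} 154 (2018).

\bibitem[Lus72]{Lus} G.~Lusztig. Novikov's higher signature and families of elliptic operators. \emph{J. Differential Geom.} 7 (1972).

\bibitem[Mes07]{Mess} G.~Mess. Lorentz spacetimes of constant curvature. \emph{Geom. Dedicata} 126 (2007).

\bibitem[Raj04]{Raj} C.~S. Rajan. On the non-vanishing of the first Betti number of hyperbolic three manifolds. \emph{Math. Ann.} 330 (2004).

\bibitem[Sca02]{Sca} K.~P. Scannell. Local rigidity of hyperbolic 3-manifolds after Dehn surgery. \emph{Duke Math. J.} 114 (2002).

\bibitem[SST23]{SST} A.~Seppi, G.~Smith and J.~Toulisse. On complete maximal submanifolds in pseudo-hyperbolic space. arXiv:2305.15103.

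\bibitem[Tis70]{Tis} D.~Tischler. On fibering certain foliated manifolds over $S^1$. \emph{Topology} 9 (1970).

\bibitem[Tou16]{Tou} J.~Toulisse. Maximal surfaces in anti-de Sitter 3-manifolds with particles. \emph{Ann. Inst. Fourier} 66 (2016).

\end{thebibliography}

\end{document}
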